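# Toeplitz operators on singular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Szegő kernel and the traces of Toeplitz operators have complete asymptotic expansions on every graded quotient of the Drury–Arveson, Hardy or Bergman module of the ball, with no restriction on the singularities. Fractional powers and logarithms occur. We deduce the meromorphic continuation of the associated zeta functions, a Weyl law for the commutators in the Arveson–Douglas conjecture, and a complete expansion of the arithmetic Hilbert function of any flat projective scheme over $\mathbb Z$. The main tool is a theorem stating that the Fock space projection onto a polynomial module is a $C^\infty$ function on the Quot scheme.

## 1. Introduction

Denote by $\mathbb S$ the boundary of the unit ball of $\mathbb C^d$, by $d\sigma$ its normalized surface measure, and by $R=\bigoplus R_k$ the ring $\mathbb C[z_1,\dots,z_d]$, graded by degree. For $\alpha>-d-1$, the kernel $(1-\langle z,w\rangle)^{-\alpha-d-1}$ defines a Hilbert space $A^2_\alpha$ of holomorphic functions on the ball. The values $\alpha=-d,-1,0$ give the Drury–Arveson, Hardy and Bergman spaces.

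Let $M\subset R^r$ be a graded submodule of infinite codimension. Its orthogonal complement in $A^2_\alpha\otimes\mathbb C^r$ is
$$\mathcal H=\bigoplus_k\mathcal H_k,\qquad \mathcal H_k=R_k^r\ominus M_k .$$
We write $S_j$ for the compression to $\mathcal H$ of multiplication by $z_j$. The support of $R^r/M$ is a homogeneous variety $V\subset\mathbb C^d$, of some dimension $n\ge1$. The study of these operators has been guided by the following statement [2], [14].

**Arveson–Douglas conjecture.** *The commutators $[S_i^*,S_j]$ lie in the Schatten class $\mathcal S^q$ whenever $q>n$.*

Cases of it were settled by Arveson [2] (monomial modules, $q>d$), by Guo and Wang [20] (principal ideals with $q>d$, and ideals in at most three variables), by Kennedy and Shalit [23] (unions of subspaces), and by Engliš and Eschmeier [16] (ideals of varieties smooth outside the origin). The general case has just been proved by Bruce and Dor-On [7] and by Ding, Fang and Tang [11]; see [12] for non-homogeneous modules.

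The argument of [16] yields much more than the conjecture asks for. It identifies the $S_j$ with generalized Toeplitz operators on the manifold $V\cap\mathbb S$. This makes available the theory of Boutet de Monvel, Guillemin and Sjöstrand [5], [6], with its kernel expansions (see also [25]), Weyl laws and trace expansions. That theory needs a manifold. Expansions are known for orbifolds [8] and for the kernels attached to submanifolds [18], but for a general singular $V$ the proofs of the conjecture give upper bounds and no asymptotics. Our aim is to supply the asymptotics, to all orders and for every $M$.

Let $\mathcal T$ be the unital $*$-algebra generated by the $S_j$. By a *Toeplitz operator* on $\mathcal H$ we mean either an element of $\mathcal T$, or an operator $g(T')$ where $g\in C^\infty(\mathbb R)$ and $T'\in\mathcal T$ is selfadjoint and preserves each $\mathcal H_k$. Let $T_k$ be the compression of $T$ to $\mathcal H_k$, extended by zero on $M_k$. For $x\in\mathbb S$ let $e_{x,k}$ be the polynomial $\langle\cdot,x\rangle^k$ divided by its norm, and let $\varepsilon_1,\dots,\varepsilon_r$ be the standard basis of $\mathbb C^r$. The Berezin symbol of $T_k$ and the trace of $T_k$ are given by
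$$\widetilde T_k(x)=\sum_{i=1}^r\langle T_k(e_{x,k}\varepsilon_i),e_{x,k}\varepsilon_i\rangle,\qquad \operatorname{Tr}T_k=\dim R_k\int_{\mathbb S}\widetilde T_k\,d\sigma. \tag{1}$$
When $T$ is the identity, $\dim R_k\cdot\widetilde T_k$ is the trace, on the diagonal, of the degree $k$ part of the Szegő kernel of the quotient module.

**Main Theorem.** *For every $M$ there are a positive integer $N$, a real-analytic manifold $Y$, and a proper real-analytic map $\beta:Y\to\mathbb S\times\mathbb R$ which is a diffeomorphism over $\mathbb S\times(\mathbb R\setminus\{0\})$, such that the following holds for all $\alpha$ and all Toeplitz operators $T$ on $\mathcal H$.*

(a) *There is $u_T\in C^\infty(Y)$ such that, uniformly in $x\in\mathbb S$,*
$$\widetilde T_k(x)=u_T\big(\beta^{-1}(x,k^{-1/2})\big)+O(k^{-\infty}).$$

(b) *For every $\varphi\in C^\infty(\mathbb S)$ there is a complete asymptotic expansion, as $k\to\infty$,*
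$$\dim R_k\int_{\mathbb S}\varphi\,\widetilde T_k\,d\sigma\ \sim\ c_0k^{n-1}+\sum_{j=1}^\infty\sum_{l=0}^{2d-1}c_{jl}\,k^{\,n-1-j/N}(\log k)^l. \tag{2}$$
*In particular, $\operatorname{Tr}T_k$ has such an expansion.*

(c) *The function $\sum_{k\ge1}k^{-s}\operatorname{Tr}T_k$ continues meromorphically to $\mathbb C$. Its poles lie among the points $n-j/N$, $j\ge0$, and have order at most $2d$. The pole at $s=n$ is at most simple.*

Thus the Szegő kernel of any projective scheme becomes smooth after finitely many blow-ups, and the Szegő limit theorem for $\operatorname{Tr}g(T'_k)$ holds to all orders. The shape of (2) cannot be simplified: a cuspidal cubic produces $k^{1/3}$, and a quadric cone produces $\log k$.

We give two applications. Theorem 5 replaces the bound $s_l([S_i^*,S_j])=O(l^{-1/n})$ of [7] for the singular values by a limit, and computes the limit for every reduced variety. Theorem 6 extends the arithmetic Hilbert–Samuel formula to all orders. Throughout, $\mathcal H$ carries the quotient norm, as in the conjecture; we do not treat the $L^2$ norm on a singular $V$.

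The proof has two ingredients. The first is a division theorem in the Fock space which is uniform over a Quot scheme. It occupies Sections 2 and 3. Translating the module in the Fock space and using compactness of the family of translates is the device behind [7], and Hilbert schemes and Gaussian division appear in [12]. We prove the estimates that we need, and claim no novelty for the commutator bound which they imply. The second ingredient is the new one: the orthogonal projection onto the module is *infinitely differentiable* on the Quot scheme. This is proved in Section 4. It reduces Main Theorem to resolving the singularities of a single rational map, which is done in Section 5. Section 6 contains the applications and examples.

## 2. Families of polynomial modules

We view $\mathbb C^d$ as the chart $z_0=1$ of $\mathbb P^d$, so that forms of degree $l$ become elements of $R_{\le l}$. Let $\mathcal K_t$, $t\in\mathfrak Q$, be all the coherent subsheaves of $\mathcal O_{\mathbb P^d}^r$ with a given Hilbert polynomial. Let $\mathcal J_t\subset\mathcal O^r$ be the analytic sheaf that $\mathcal K_t$ defines on $\mathbb C^d$. We use three standard facts.

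**(Q1)** There is $m\ge1$ such that every $\mathcal K_t$ is $m$-regular and
$$t\mapsto E_0(t):=H^0(\mathcal K_t(m))\subset R^r_{\le m}$$
identifies $\mathfrak Q$ with a closed algebraic subset of a Grassmannian. This is Grothendieck's construction of the Quot scheme [22, §2.2]. In particular $\mathfrak Q$ is compact. A map from a manifold into $\mathfrak Q$ will be called smooth if it is smooth as a map into the Grassmannian.

**(Q2)** By $m$-regularity, $\bigoplus_{l\ge m}H^0(\mathcal K_t(l))$ has a linear free resolution [15]. Its length is at most $d$, because the module has positive depth. Its ranks are determined by the Hilbert polynomial.

To write it down, put $\mathbf E_{-1}=E_{-1}(t)=\mathbb C^r$ and $\mathbf E_i=R^r_{\le m}\otimes(R_{\le1})^{\otimes i}$. Let $D_i(z):\mathbf E_i\to\mathbf E_{i-1}$ evaluate the last factor at $z$. For $i\ge1$ let
$$E_i(t)=\{e\in E_{i-1}(t)\otimes R_{\le1}:\ D_{i-1}(z)D_i(z)e=0\text{ for all }z\}.$$
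Then $E_{d+1}(t)=0$, and the sequence of analytic sheaves
$$0\to E_d(t)\otimes\mathcal O\xrightarrow{D_d}\cdots\xrightarrow{D_1}E_0(t)\otimes\mathcal O\xrightarrow{D_0}\mathcal J_t\to0 \tag{3}$$
is exact on $\mathbb C^d$. We denote the image of $D_i$ in (3) by $\mathcal J_t^{(i)}$. The spaces $E_i(t)$ are kernels of maps of constant rank. Hence they depend continuously on $t$, and smoothly along every smooth map into $\mathfrak Q$.

**(Q3)** The translations $\tau_\lambda f=f(\cdot+\lambda)$ extend to automorphisms of $\mathbb P^d$. They act on $\mathfrak Q$ and on each $\mathbf E_i$ (trivially for $i=-1$), and
$$E_i(\tau_\lambda t)=\tau_\lambda E_i(t),\qquad \tau_\lambda D_i(z+\lambda)=D_i(z)\tau_\lambda. \tag{4}$$

On $\mathbf E_i$ we have $\tau_\lambda=\exp\sum\lambda_j\xi_j$ with commuting nilpotent operators $\xi_j$. Give $R_{\le m}$ and $R_{\le1}$ the inner products in which the monomials are orthogonal and those of degree $l$ have length $\epsilon^{-l}$. Then $\|\xi_j\|\le(m+d)\epsilon$ on $\mathbf E_i$ for $i\le d$. We fix $\epsilon$ so small that $\sum_j\|\xi_j\|^2\le\frac14$.

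**Proposition 1.** *For each $\rho>0$ there are $\rho'\in(0,\rho)$ and $C$ with the following property. If $t\in\mathfrak Q$, $0\le i\le d$, and $f$ is a section of $\mathcal J^{(i)}_t$ on the ball $B(0,\rho)$, then $f=D_ig$ on $B(0,\rho')$ for a holomorphic $g$ with values in $E_i(t)$ and $\sup|g|\le C\|f\|_{L^2(B(0,\rho))}$.*

*Proof.* By compactness it suffices to treat $t$ near a given $t_0$. There we identify $E_i(t)$ continuously with $E_i(t_0)$, and write $D_i^t$ for the differentials.

For a compact set $K$, let $A(K)$ be the uniform closure of the functions holomorphic near $K$. Douady's theorem on privileged neighbourhoods [13, §7] provides a compact polycylinder $K\subset B(0,\rho)$, with $0$ in its interior, such that the complex of Banach spaces $X_i=A(K)\otimes E_i(t_0)$, $i\ge-1$, with differentials $D_i^{t_0}$, has closed ranges and is exact at every $X_i$ with $i\ge0$.

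By the open mapping theorem, each $g\in X_i$ can be written as
$$g=g'+D^{t_0}_{i+1}g'',\qquad \|g'\|\le C\|D_i^{t_0}g\|,\quad\|g''\|\le C\|g\|.$$
The differentials are norm continuous in $t$. So for $t$ near $t_0$,
$$\|g-D^t_{i+1}g''\|\le C\|D_i^tg\|+\tfrac12\|g\|.$$
By Cartan's Theorem B, $f=D_i^tg$ for some $g\in X_i$. Replacing $g$ by $g-D^t_{i+1}g''$ does not change $D_i^tg$. If $f\neq 0$, repeating this step gives a solution with $\|g\|\le3C\sup_K|f|$. Finally, $\sup_K|f|$ is bounded by a multiple of the $L^2$ norm of $f$. ∎

## 3. Division and localization in the Fock space

Put $d\gamma=\pi^{-d}e^{-|z|^2}dz$ and $\langle z\rangle=(1+|z|^2)^{1/2}$. For $s\in\mathbb R$ let $L_s$ be the space of functions with
$$\|u\|_s^2=\int|u|^2\langle z\rangle^{2s}d\gamma<\infty.$$
Their values lie in a finite-dimensional Hilbert space which will be clear from the context. The Fock space $\mathcal F$ consists of the entire functions in $L_0$, and $\Pi$ is the orthogonal projection onto it. The operators
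$$W_\lambda u(z)=e^{-\langle z,\lambda\rangle-|\lambda|^2/2}u(z+\lambda)$$
are unitary on $L_0$ and commute with $\Pi$. All constants in this section are independent of $t\in\mathfrak Q$.

For functions and forms with values in $E_i(t)$ we also use the norm $\|u\|_{s,\tau}$, defined as the $L_s$ norm of $z\mapsto\tau_zu(z)$. It equals $\|u\|_s$ when $i=-1$. The entries of $\tau_z^{\pm1}$ are polynomials of degree at most $a=m+d$, and $\tau_zD_i(z)=D_i(0)\tau_z$. Hence
$$C^{-1}\|u\|_{s-a}\le\|u\|_{s,\tau}\le C\|u\|_{s+a},\qquad \|D_iu\|_{s,\tau}\le C\|u\|_{s,\tau}. \tag{5}$$

Recall the $L^2$ existence theorem [9, Ch. VIII, §§4 and 6]. If a Hermitian holomorphic bundle over $\mathbb C^d$ has Nakano curvature at least $c>0$, then every smooth, square-integrable, $\bar\partial$-closed $(0,q)$-form with $q\ge1$ has a smooth $\bar\partial$-primitive, with an $L^2$ bound depending only on $c$.

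The trivial bundle with fibre $E_i(t)$ and metric $|\tau_ze|$ is isometric to the holomorphic subbundle $z\mapsto\tau_zE_i(t)$ of a flat bundle. The second fundamental form of this subbundle consists of compressions of the $\xi_j$, so its Nakano curvature is at least $-\frac14$. We may replace $\langle z\rangle^{2s}$ by the equivalent weight $(b+|z|^2)^s$, with $b$ so large that its logarithm has complex Hessian of norm at most $\frac14$. Together with the Gaussian, the curvature is then at least $\frac12$. Thus every smooth $\bar\partial$-closed $(0,q)$-form $\eta$ of finite norm with values in $E_i(t)$, $q\ge1$, can be written as
$$\eta=\bar\partial v,\qquad v\text{ smooth with values in }E_i(t),\qquad\|v\|_{s,\tau}\le C_s\|\eta\|_{s,\tau}. \tag{6}$$

The next proof follows the pattern of cohomology with bounds [21, §7.6]. The norms $\|\cdot\|_{s,\tau}$ prevent any loss of weight.

**Proposition 2.** (i) *Let $0\le i\le d$ and $s\in\mathbb R$. Every global section $f$ of $\mathcal J_t^{(i)}$ with $\|f\|_{s,\tau}<\infty$ equals $D_ig$ for an entire $g$ with values in $E_i(t)$ and $\|g\|_{s,\tau}\le C_s\|f\|_{s,\tau}$.*

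(ii) *There is a lattice $\Lambda$ such that the balls $B_\lambda=B(\lambda,1)$, $\lambda\in\Lambda$, cover $\mathbb C^d$ and the following holds. Given $u\in L_0$ and sections $f_\lambda$ of $\mathcal J_t$ on $B_\lambda$, there is a global section $f$ of $\mathcal J_t$ with*
$$\|u-f\|_0^2\le C\sum_{\lambda\in\Lambda}\int_{B_\lambda}|u-f_\lambda|^2d\gamma .$$

*Proof.* By (4), the map $f\mapsto\tau_\lambda W_\lambda f$ carries the complex (3) for $t$ near $\lambda$ to the complex for $\tau_\lambda t$ near $0$. On a ball of radius at most $1$ about $\lambda$, the norm $\|f\|_{s,\tau}$ is comparable to $\langle\lambda\rangle^s$ times the $L^2$ norm of the image. So Proposition 1 holds about every centre, in the norms $\|\cdot\|_{s,\tau}$, with uniform constants.

Put $\rho_0=1$ and $\rho_{i+1}=\min(\rho_i/4,(\rho_i/2)')$. Choose a lattice $\Lambda$ and a function $0\le\chi\in C_c^\infty(B(0,\rho_{d+1}))$ whose translates $\chi_\lambda$, $\lambda\in\Lambda$, add up to $1$.

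A $q$-cochain of radius $\rho$ is a family $c$ of holomorphic functions $c_{\lambda_0\dots\lambda_q}$ on the sets $\bigcap_jB(\lambda_j,\rho)$, $\lambda_j\in\Lambda$. Its norm $\|c\|$ is the $\ell^2$ sum of the norms $\|\cdot\|_{s,\tau}$ of its components. The Čech coboundary $\delta$ is bounded. For $\rho\ge\rho_{d+1}$ define the smooth form
$$\omega(c)=\sum c_{\lambda_0\dots\lambda_q}\,\chi_{\lambda_0}\,\bar\partial\chi_{\lambda_1}\wedge\dots\wedge\bar\partial\chi_{\lambda_q}.$$
Then $\|\omega(c)\|_{s,\tau}\le C\|c\|$. Since $\sum\chi_\lambda=1$, we also have $\omega(\delta c)=\bar\partial\omega(c)$.

We claim that *if $c$ is a $q$-cocycle of radius $\rho_i$ with values in $\mathcal J_t^{(i)}$, then $\omega(c)=D_i\eta$ for a smooth $\bar\partial$-closed form $\eta$ with values in $E_i(t)$ and $\|\eta\|_{s,\tau}\le C_s\|c\|$.*

This is trivial for $i=d+1$, and we use descending induction. If $\bigcap_jB(\lambda_j,\rho_{i+1})$ is nonempty, then $B(\lambda_0,\rho_i/2)\subset\bigcap_jB(\lambda_j,\rho_i)$. Proposition 1 therefore gives a cochain $g$ of radius $\rho_{i+1}$ with $D_ig=c$ and $\|g\|\le C_s\|c\|$. As $D_i\delta g=0$, the cocycle $\delta g$ has values in $\mathcal J_t^{(i+1)}$. By the induction hypothesis and (6),
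$$\bar\partial\omega(g)=\omega(\delta g)=D_{i+1}\bar\partial v,\qquad\|v\|_{s,\tau}\le C_s\|c\|.$$
The form $\eta=\omega(g)-D_{i+1}v$ proves the claim.

Part (i) is the case $q=0$, with $c$ the family of restrictions of $f$.

For (ii), apply the claim with $q=1$ and $i=s=0$ to $c_{\lambda\mu}=f_\mu-f_\lambda$. Here $\|c\|^2$ is bounded by a multiple of the sum in (ii). Using (6) once more, we get
$$\bar\partial\sum\chi_\lambda f_\lambda=D_0\bar\partial v,\qquad\|D_0v\|_0\le C\|c\|.$$
So $f=\sum\chi_\lambda f_\lambda-D_0v$ is entire and satisfies the estimate. Locally $f$ is the image under $D_0$ of a smooth $E_0(t)$-valued function. Taking the holomorphic part of the Taylor series shows that each germ of $f$ lies in the formal completion of $\mathcal J_t$. By Krull's theorem it lies in $\mathcal J_t$. ∎

Sections of a coherent subsheaf are closed under locally uniform limits. So the global sections of $\mathcal J_t$ in $L_0$ form a closed subspace. Let $P_t$ be the orthogonal projection onto it.

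**Corollary 3.** *On every $L_s$, the operator $P_t$ is bounded uniformly in $t$, and is an idempotent whose range consists of the sections of $\mathcal J_t$ in $L_s$. The commutators $[P_t,z_j]$ are uniformly bounded on $L_0$.*

*Proof.* We pass from a spectral gap to locality by polynomial approximation, as in [10]. Let $H_\lambda$ be the orthogonal projection of $L_0$ onto the complement, in $L^2(B_\lambda,d\gamma)$, of the sections of $\mathcal J_t$. Put $H=\sum_\lambda H_\lambda$. Then $0\le H\le C_0$ and $\operatorname{Ker}H=\operatorname{Ran}P_t$. Proposition 2(ii) says that $H\ge c(I-P_t)$ for some $c>0$. With $K=I-H/C_0$ we therefore have
$$P_t=I+\sum_{l\ge0}(K^{l+1}-K^l),\qquad\|K^{l+1}-K^l\|\le(1-c/C_0)^l.$$

The $l$-th term enlarges supports by at most $2l+2$. Decomposing $\mathbb C^d$ into unit cubes, we see that its norm on $L_s$ is at most $C_s(l+1)^{|s|+2d}(1-c/C_0)^l$. Likewise its commutator with $z_j$ has norm at most $C(l+1)^{2d+1}(1-c/C_0)^l$ on $L_0$. Both bounds are summable.

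Hence $K^l\to P_t$ in the operator norm of $L_s$. It follows that $P_t$ is an idempotent onto the kernel of $H$ in $L_s$, and this kernel consists of the sections of $\mathcal J_t$. ∎

The corollary applies in particular to $\Pi$. Put
$$Q_t=\Pi-P_t,\qquad A_j(t)=Q_t\bar z_jQ_t,\qquad A_j^*(t)=Q_tz_jQ_t,$$
the last two being considered on $\bigcap_sL_s$. Clearly
$$W_\lambda Q_tW_\lambda^*=Q_{\tau_\lambda t},\qquad W_\lambda z_jW_\lambda^*=z_j+\lambda_j. \tag{7}$$
On entire functions $\Pi\bar z_j=\partial_j$, and $Q_tz_jP_t=0$. Therefore
$$[A_i(t),A_j^*(t)]=\delta_{ij}Q_t-(P_tz_iQ_t)^*(P_tz_jQ_t). \tag{8}$$
This operator is bounded, because $P_tz_jQ_t=[P_t,z_j]Q_t$.

## 4. The case of the Fock space

An operator on $\bigcup_sL_s$ has *order at most $b$* if it is bounded from $L_{s+b}$ to $L_s$ for all real $s$. Its adjoint for the $L_0$ pairing then has the same property.

A family $X(y)$, with $y$ in a manifold, will be called *smooth* if for each $l$ there is $b$ such that $y\mapsto X(y)$ is of class $C^l$ in the norm of operators $L_{s+b}\to L_s$, for all $s$. Sums and products of smooth families are smooth.

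No homogeneity is assumed in the following theorem, and the varieties involved may degenerate, collide or move off to infinity.

**Theorem 4.** *If $y\mapsto t(y)$ is a smooth map from a manifold into $\mathfrak Q$, then $P_{t(y)}$ is a smooth family.*

*Proof.* Locally in $y$, choose smooth orthonormal frames of $E_0(t(y))$ and $E_1(t(y))$. Then $D_0$ and $D_1$ become matrices of polynomials of bounded degree with coefficients smooth in $y$. In this proof $D_i$ stands for the operator $u\mapsto D_i\Pi u$. Thus $D_0$, $D_1$, their adjoints, and
$$\Delta=D_0^*D_0+D_1D_1^*$$
are smooth families. We shall invert $\Delta$ with uniform bounds.

For $i=0,1,2$ let $P^{(i)}$ be the orthogonal projection onto the sections of $\mathcal J_t^{(i)}$ in $L_0$, so that $P^{(0)}=P_t$. For $i\ge1$, the sheaf $\mathcal J_t^{(i)}$ comes from the image of $E_i(t)\otimes\mathcal O(-1)$ in $\mathbf E_{i-1}\otimes\mathcal O$ on $\mathbb P^d$. By (Q2), the Hilbert polynomial of this image does not depend on $t$. So Corollary 3, for another Quot scheme, applies to $P^{(i)}$.

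Let $i\in\{0,1\}$, and let $u\in L_s$ have values in $E_{i-1}(t)$. By Proposition 2(i) and (5), there is an entire $g$ with $D_ig=P^{(i)}u$ and $\|g\|_{s-2a}\le C_s\|u\|_s$. Set
$$G_iu=g-P^{(i+1)}g .$$
Two entire solutions in $\bigcup_sL_s$ differ by a section of $\mathcal J_t^{(i+1)}$, which $P^{(i+1)}$ fixes. So $G_i$ is well defined and linear. It has order at most $2a$, with bounds independent of $t$. By construction,
$$\begin{gathered}D_iG_i=P^{(i)},\qquad G_iD_i=\Pi-P^{(i+1)},\qquad G_iP^{(i)}=G_i,\\ P^{(i+1)}G_i=0,\qquad P^{(i)}D_i=D_i,\qquad D_iP^{(i+1)}=0.\end{gathered} \tag{9}$$
In particular $D_0G_1^*=D_0P^{(1)}G_1^*=0$ and $D_1^*G_0=D_1^*P^{(1)}G_0=0$.

Put $\Gamma=G_0G_0^*+G_1^*G_1$. It has order at most $4a$, uniformly in $t$, and $\Gamma=\Pi\Gamma\Pi$. By (9),
$$\Delta\Gamma=D_0^*P^{(0)}G_0^*+D_1(\Pi-P^{(2)})G_1=(\Pi-P^{(1)})+P^{(1)}=\Pi.$$
Taking adjoints gives $\Gamma\Delta=\Pi$. Consequently
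$$\Gamma(y)-\Gamma(y')=\Gamma(y)\big(\Delta(y')-\Delta(y)\big)\Gamma(y').$$

This identity and the uniform bounds show that $\Gamma$ is locally Lipschitz as a family of some fixed order. Inserting this back into the identity shows that, as a family of some larger order, $\Gamma$ is $C^1$ with $\partial\Gamma=-\Gamma(\partial\Delta)\Gamma$. If $\Gamma$ is $C^l$ in some order, the last formula shows that it is $C^{l+1}$ in a larger one. Hence $\Gamma$ is a smooth family. So is $P_t$, since (9) gives $P_t=D_0\Gamma D_0^*$. ∎

## 5. Proof of Main Theorem

The module $M\otimes\mathbb C[z_0]$ defines a point $t_0$ of a Quot scheme $\mathfrak Q$, with $E_0(t_0)=M\cap R^r_{\le m}$. Since $M$ is graded, the homogeneous components of a section of $\mathcal J_{t_0}$ lie in $M$. So the range of $P_{t_0}$ is the closure of $M$ in $\mathcal F\otimes\mathbb C^r$. We abbreviate $Q_{t_0}$ and $A_j(t_0)$ to $Q$ and $A_j$.

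Put $\nu=\alpha+d+1$. Dividing polynomials of degree $k$ by $\sqrt{\nu(\nu+1)\cdots(\nu+k-1)}$ defines a unitary map $A^2_\alpha\to\mathcal F$. It does not change Berezin symbols. It identifies $\mathcal H$ with the range of $Q$, and then
$$S_j=(k+\nu)^{-1/2}A_j^*\quad\text{on }\mathcal H_k. \tag{10}$$

Polynomials of degree $k$ live near the sphere of radius $\sqrt k$ in the Fock space. We therefore translate by $\lambda=x/h$, where $x\in\mathbb S$ and $h=k^{-1/2}$.

*Construction of $Y$.* The Plücker coordinates of $\tau_\lambda E_0(t_0)$ are polynomials in $\lambda$ without common zeros. Substitute $\lambda=x/h$ and clear denominators. This gives polynomials $p_\mu(x,h)$ on $\mathbb S\times\mathbb R$ with no common zero where $h\ne0$.

We use Hironaka's principalization theorem in the form [4, Theorem 1.10]. For an ideal generated by polynomials on a real algebraic manifold, with nowhere dense zero set, it gives a proper real-analytic map $\beta$ from a manifold $Y$, composed of finitely many blow-ups, such that $\beta$ is a diffeomorphism over the complement of the zero set and the pulled-back ideal is locally generated by a monomial. Apply this to the ideal generated by all $h\operatorname{Re}p_\mu$ and $h\operatorname{Im}p_\mu$, and regard $x$ and $h$ as functions on $Y$.

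Locally on $Y$, the function $h$ divides a monomial, so it is a monomial times a unit. Also, the $hp_\mu$ are products of one monomial with real-analytic functions that have no common zero. Hence $\tau_{x/h}t_0$ extends to a real-analytic map $y\mapsto t(y)$ from $Y$ into the Grassmannian. Its values lie in $\mathfrak Q$, since $\mathfrak Q$ is closed and $\{h\neq0\}$ is dense. By Theorem 4, $Q_{t(y)}$ is a smooth family on $Y$.

*Extracting one degree.* Let $X=\Pi X\Pi$ be an operator of finite order. Regarding the $\varepsilon_i$ as constant functions, put
$$\Phi_X(w)=\sum_i\langle(X\varepsilon_i)(w),\varepsilon_i\rangle,\qquad[X]_s=\max_i\|X\varepsilon_i\|_s .$$
Cauchy's estimates for $W_wX\varepsilon_i$ on the unit ball show that a derivative of $\Phi_X$ of order $l$ is bounded at $w$ by $C_{s,l}[X]_s\langle w\rangle^{l-s}e^{|w|^2/2}$, for every $s$.

Fix $\kappa\in C_c^\infty(-\pi,\pi)$ equal to $1$ near $0$. For $x\in\mathbb S$ and $h\in\mathbb R$ define
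$$\Psi(X,x,h)=\frac1{\sqrt{2\pi}}\int_{\mathbb R}\kappa(h\theta)\exp\Big(\frac{e^{ih\theta}-1-ih\theta}{h^2}\Big)\,\Phi_X\Big(\frac{e^{ih\theta}-1}h\,x\Big)\,d\theta. \tag{11}$$
At $h=0$ the integrand is understood to be $e^{-\theta^2/2}\Phi_X(i\theta x)$.

Let $w$ denote the argument of $\Phi_X$ in (11). The real part of the exponent is exactly $-|w|^2/2$. For $|h\theta|\le\pi$ we have $|w|\ge2|\theta|/\pi$, and all derivatives of $w$ and of the exponent with respect to $(x,h)$ are bounded by powers of $\langle\theta\rangle$. So the integrand and its derivatives decrease rapidly in $\theta$. We conclude that $|\Psi(X,x,h)|\le C[X]_2$, and that *$\Psi(X(y),x,h)$ is a $C^\infty$ function of $(y,x,h)$ whenever $X(y)$ is a smooth family.*

Suppose now that $X$ preserves degrees. Let $h=k^{-1/2}$, $\lambda=x/h$ and $X^\lambda=W_\lambda XW_\lambda^*$. The normalized reproducing kernel of $\mathcal F$ is
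$$e_\lambda=W_\lambda^*1=e^{-k/2}\sum_l\sqrt{k^l/l!}\ e_{x,l}.$$
Computing $\sum_i\langle X(e_\lambda\varepsilon_i),e_{e^{i\theta}\lambda}\varepsilon_i\rangle$ from each of these two expressions gives
$$\sum_le^{il\theta}\,\frac{e^{-k}k^l}{l!}\,\widetilde X_l(x)=e^{k(e^{i\theta}-1)}\,\Phi_{X^\lambda}\big((e^{i\theta}-1)\lambda\big).$$
Take the $k$-th Fourier coefficient and replace $\theta$ by $h\theta$. Inserting $\kappa(h\theta)$ affects only a region $|\theta|\ge c/h$. Hence for every $s>1$,
$$\widetilde X_k(x)=b_k\,\Psi(X^\lambda,x,h)+O\big(h^{s-1}[X^\lambda]_s\big),\qquad b_k=\frac{k!\,e^k}{\sqrt{2\pi k}\,k^k}. \tag{12}$$
By Stirling's series and Borel's lemma, $b_k$ agrees up to $O(k^{-\infty})$ with a smooth function of $h$ that equals $1$ at $h=0$.

*Proof of* (a). Let first $T\in\mathcal T$, written as a linear combination of words in the $S_j$ and $S_j^*$. Only words with equally many starred and unstarred letters contribute to $T_k$. By (10), for large $k$ such a word acts on $\mathcal H_k$ as
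$$c(h)\,Q(h\zeta_1)Q(h\zeta_2)\cdots(h\zeta_{2p})Q .$$
Here each $\zeta_i$ is some $z_j$ or $\bar z_j$, and $c$ is a smooth function with $c(0)=1$.

By (7), conjugation by $W_{x/h}$ replaces $Q$ by $Q_{t(y)}$ and $hz_j$ by $x_j+hz_j$, where $y=\beta^{-1}(x,h)$. Summing over the words, we obtain a smooth family on all of $Y$, of the form
$$X(y)=f(x)\,Q_{t(y)}+hX'(y). \tag{13}$$
The family $X'$ is smooth too, and $f$ is obtained by substituting $x_j,\bar x_j$ for $S_j,S_j^*$ in these words. Since $\beta$ is proper, each $[X(y)]_s$ is bounded for $|h|\le1$. So (12) proves (a) for $T$.

Now let $T=g(T')$. Represent $T'$ by a formally selfadjoint expression, so that the function $f$ in (13) is real. For fixed $x$, apply (12) to $(T'-f(x))^j$. By (13), the Berezin symbol of this operator at $x$ is $h^ju_j(y)+O(k^{-\infty})$, uniformly in $x$, with $u_j\in C^\infty(Y)$.

On the spectrum of $T'$, the function $g$ differs from its Taylor polynomial of degree $2L-1$ at $f(x)$ by at most $C_L(\,\cdot-f(x))^{2L}$. The Berezin symbol is a positive functional. Hence
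$$\widetilde T_k(x)=\sum_{j<2L}\frac{g^{(j)}(f(x))}{j!}\,h^ju_j(y)+O(h^{2L})$$
for every $L$. Borel summation in $h$ produces $u_T$. ∎

*Proof of* (b) *and* (c). Put $u=\varphi(x)u_T$ and
$$I(h)=\int_{\mathbb S}u(\beta^{-1}(x,h))\,d\sigma(x),\qquad h>0.$$
We expand $I$ by the classical method of [3]. Cover the compact set $\{h=0\}\subset Y$ by finitely many coordinate cubes in which $h=\pm y_1^{a_1}\cdots y_{2d}^{a_{2d}}$. Let $N_0$ be a common multiple of all the nonzero exponents. After multiplying $u$ by a cutoff in $h$, we may assume that it is supported in the union of the cubes.

The Jacobian of $\beta$ does not vanish on the open orthants of a cube, so it has constant sign on each of them. By a partition of unity, $F(s)=\int_0^\infty h^sI(h)\,dh$ is therefore a finite sum of integrals
$$\int_{y_1,\dots,y_{2d}>0}y_1^{a_1s}\cdots y_{2d}^{a_{2d}s}\,\psi(y)\,dy,\qquad\psi\in C_c^\infty(\mathbb R^{2d}).$$
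Integrate by parts repeatedly in the variables with $a_i\neq0$. This continues $F$ meromorphically to $\mathbb C$, with poles of order at most $2d$ at negative points of $N_0^{-1}\mathbb Z$. It also shows that $F$ decreases rapidly in vertical strips.

Mellin inversion and a shift of the contour now expand $I(h)$, as $h\downarrow0$, in terms $h^{j/N_0-1}(\log h)^l$ with $j\ge1$ and $l\le2d-1$. Since $\dim R_k$ is a polynomial in $k$, part (a) shows that the left side of (2) has a complete expansion with exponents in $N^{-1}\mathbb Z$, where $N=2N_0$.

The symbol $|\widetilde T_k|$ is at most $\|T\|$ times the symbol of the identity of $\mathcal H$. By (1), the left side of (2) is thus $O(\dim\mathcal H_k)=O(k^{n-1})$. All larger terms therefore vanish, which proves (b).

Part (c) follows, because $\sum_kk^{\gamma-s}(\log k)^l=(-1)^l\zeta^{(l)}(s-\gamma)$ has a single pole, of order $l+1$, at $s=\gamma+1$. ∎

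## 6. Applications and examples

We return first to the commutators. Let $V_n$ be the set of nonsingular points of $V$ at which $V$ has dimension $n$. For $x\in V_n\cap\mathbb S$ let $(p_{ij}(x))$ be the matrix of the orthogonal projection of $\mathbb C^d$ onto $T_xV\ominus\mathbb Cx$.

**Theorem 5.** *For every $M$, the limit $\lim_{l\to\infty}l\,s_l([S_i^*,S_j])^n$ exists and is finite. If $M$ is the ideal of all polynomials vanishing on a homogeneous variety $V$, the limit equals*
$$\frac1{2n\pi^n}\int_{V_n\cap\mathbb S}|p_{ij}|^n\,d\mathrm{vol}_{2n-1}.$$

Since $\sum_ip_{ii}=n-1$, the range $q>n$ in the conjecture is sharp for every variety with $n\ge2$. The limit is also the Dixmier trace of $|[S_i^*,S_j]|^n$. That such traces can be computed for smooth $V$ is pointed out in [16].

*Proof.* By (10), on $\mathcal H_k$ we have
$$k[S_i^*,S_j]=Z_k+O(1/k),\qquad Z_k=[A_i,A_j^*]-k^{-1}A_j^*A_i .$$
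By (8), the $Z_k$ are uniformly bounded. Let $\mu_k$ be $k^{1-n}$ times the counting measure of the singular values of $k[S_i^*,S_j]$ on $\mathcal H_k$. These measures have bounded mass and a common compact support in $[0,\infty)$. Each even moment is bounded and, by Main Theorem, has an expansion in powers and logarithms of $k$. So it converges, and $\mu_k$ tends weakly to a measure $\mu$. By dominated convergence, as $\delta\downarrow0$,
$$\delta^n\#\{l:s_l>\delta\}=\delta^n\sum_{k\ge1}k^{n-1}\mu_k\big((\delta k,\infty)\big)+o(1)\longrightarrow\int_0^\infty u^{n-1}\mu\big((u,\infty)\big)\,du .$$
Hence $l\,s_l^n\to\frac1n\int u^nd\mu(u)$.

Now let $M$ be the ideal of $V$. Fix $x\in V_n\cap\mathbb S$ and $v\perp T_xV$. Put $x_k=(x+hv)/|x+hv|$, where $h=k^{-1/2}$. Let $y$ be a cluster point of $\beta^{-1}(x_k,h)$, and let $t=t(y)$.

The space $E_0(t_0)$ is invariant under dilations. So for $f\in E_0(t_0)$, the polynomial $w\mapsto f(x_k+hw)/h$ belongs to $E_0(\tau_{x_k/h}t_0)$. It tends to $df_x(v+w)$. Therefore $\mathcal J_t$ contains the ideal of the affine subspace $T_xV-v$. Conversely, every point of this subspace is a limit of points of $V-x_k/h$, so all elements of $E_0(t)$ vanish on it. Thus $\mathcal J_t$ is exactly the ideal of $T_xV-v$.

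The range of $Q_t$ is then the Fock space of $T_xV$ multiplied by $e^{-\langle w,v\rangle}$. It follows that
$$Q_t1=e^{-|v|^2-\langle w,v\rangle},\qquad[A_i(t),A_j^*(t)]-x_j\bar x_iQ_t=p_{ji}(x)Q_t .$$
By (7), the operator on the left of the second identity is the value at $y$ of the smooth family obtained by translating $[A_i,A_j^*]-h^2A_j^*A_i$. So (11) and (12) give, for $l=0,1,2,\dots$,
$$\big((Z_k^*Z_k)^l\big)^\sim(x_k)\longrightarrow|p_{ij}(x)|^{2l}e^{-|v|^2}. \tag{14}$$

Let $x$ range over a compact set $K\subset V_n\cap\mathbb S$, and let $|v|\le\rho$. For large $k$ the map $(x,v)\mapsto x_k$ parametrizes a tube in $\mathbb S$, with Jacobian $h^{2(d-n)}(1+o(1))$. Also $\dim R_k\,d\sigma=(1+o(1))\,k^{d-1}d\mathrm{vol}/(2\pi^d)$. By (1), (14) and bounded convergence, the contribution of the tube to $k^{1-n}\operatorname{Tr}(Z_k^*Z_k)^l$ tends to
$$\frac1{2\pi^d}\int_K|p_{ij}|^{2l}d\mathrm{vol}\int_{|v|\le\rho}e^{-|v|^2}dv .$$

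For $l=0$, as $K$ and $\rho$ increase, this tends to $\mathrm{vol}(V_n\cap\mathbb S)/(2\pi^n)$. By Wirtinger's formula this number is $\deg V/(n-1)!$, which is also $\lim k^{1-n}\dim\mathcal H_k$. So the complement of the tube contributes arbitrarily little when $l=0$. The same then holds for every $l$, because the symbol of $(Z_k^*Z_k)^l$ is at most $\|Z_k\|^{2l}$ times that of the identity.

Thus $\mu$ is the image of $d\mathrm{vol}/(2\pi^n)$ under $|p_{ij}|$, and the formula follows. ∎

Next, let $I\subset\mathbb Z[z_1,\dots,z_d]$ be a homogeneous ideal whose quotient ring $\bigoplus_k\Lambda_k$ is torsion-free of infinite rank, and let $M=I\otimes\mathbb C$. Each $\Lambda_k$ is a lattice in $\Lambda_k\otimes\mathbb R$. We give this space the quotient of the Drury–Arveson norm, known in this context as the Bombieri norm. The *arithmetic Hilbert function* is
$$\widehat H(k)=-\log\operatorname{covol}\Lambda_k .$$

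Its leading term is the subject of the arithmetic Hilbert–Samuel theorem [19], [24]. For a smooth generic fibre and $L^2$ norms, a full expansion results from the arithmetic Riemann–Roch theorem [19] and the asymptotics of analytic torsion [17]. We need neither smoothness nor reducedness.

**Theorem 6.** *For every such $I$ there are integers $j_0$, $l_0$ and a complete asymptotic expansion*
$$\widehat H(k)\sim\sum_{j\ge j_0}\sum_{l=0}^{l_0}c_{jl}\,k^{-j/N}(\log k)^l .$$

*Proof.* Let $v(k)$ be the logarithm of the covolume of $\Lambda_k$ for the Fock norm. Then $\widehat H(k)=\frac12\dim\mathcal H_k\,\log k!-v(k)$. By Stirling's series it suffices to expand $v$.

Consider the Koszul complex in degree $k$, with terms $C_i=\bigwedge^i\mathbb Z^d\otimes\Lambda_{k-i}$. The Koszul homology is a finitely generated graded module annihilated by all $z_j$. So the complex is exact over $\mathbb Z$ for large $k$.

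Let $\det'b_i$ be the product of the nonzero singular values of the differential $b_i:C_i\to C_{i-1}$. Exactness gives
$$\operatorname{covol}C_i=\operatorname{covol}(\operatorname{Ker}b_i)\,\operatorname{covol}(\operatorname{Ker}b_{i-1})\,/\det{}'b_i .$$
The Laplacian $\square_i=b_i^*b_i+b_{i+1}b_{i+1}^*$ has determinant $(\det'b_i\,\det'b_{i+1})^2$. Taking alternating sums, we get
$$\sum_{i=0}^d(-1)^i\binom di\,v(k-i)=\frac12\sum_{i=0}^d(-1)^{i+1}\,i\,\log\det\square_i. \tag{15}$$

On $\bigwedge^i\mathbb C^d\otimes\mathcal H_{k-i}$ the differential is $\sum_j\iota_j\otimes A_j^*$, where $\iota_j$ is contraction with the $j$-th basis vector. Thus $\square$ is the Fock space version of the square of Arveson's Dirac operator [1]. Since $\sum_jA_j^*A_j$ is multiplication by the degree, the anticommutation relations give
$$\square_i=(k-i)+B,\qquad B=\sum_{j,l}\iota_j^*\iota_l\otimes[A_j,A_l^*].$$
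By (8), $B$ is bounded independently of $k$. So for every $L$,
$$\log\det\square_i=\binom di\dim\mathcal H_{k-i}\,\log(k-i)+\sum_{p=1}^{L-1}\frac{(-1)^{p+1}\operatorname{Tr}B^p}{p\,(k-i)^p}+O(k^{n-1-L}).$$

Each $\operatorname{Tr}B^p$ is a fixed linear combination of traces on $\mathcal H_{k-i}$ of products of the operators $A_jA_l^*$ and $A_l^*A_j$. By (10) and Main Theorem, it has a complete expansion. By (15), so does the $d$-th difference of $v$.

By the Euler–Maclaurin formula, the partial sums of a sequence with such an expansion have one again, with the powers of the logarithm raised by at most one. Summing $d$ times proves the theorem. ∎

We finish by showing that logarithms and fractional exponents do occur in (2). For a hypersurface put
$$\Theta_t=\sum_j[A_j(t),A_j^*(t)]-(d-1)Q_t,\qquad\Theta=\Theta_{t_0}.$$
On $\mathcal H_k$ we have $\Theta=(k+\nu)\sum_jS_j^*S_j-(k+d-1)$. So $\operatorname{Tr}\Theta_k^l$ is a combination, with coefficients polynomial in $k$, of traces of elements of $\mathcal T$. It suffices to find the new terms there.

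**Example 7.** Let $d=4$, and let $M$ be generated by $z_1^2+z_2^2+z_3^2$. Then $\mathcal H_k=\bigoplus_{i\le k}z_4^{k-i}H_i$, where $H_i$ is the space of harmonic polynomials of degree $i$ in three variables. It has dimension $2i+1$.

The operator $\sum_{j\le3}[A_j,A_j^*]$ commutes with $SO(3)$, so it is a scalar on $H_i$. Its trace there is $(i+1)(2i+3)-i(2i+1)=4i+3$. Since $[A_4,A_4^*]=1$, we find that $\Theta=1/(2i+1)$ on $z_4^{k-i}H_i$. Hence
$$\operatorname{Tr}\Theta_k^2=\sum_{i=0}^k\frac1{2i+1}=\frac12\log k+O(1).$$

**Example 8.** Let $d=3$, and let $M$ be generated by $p=z_2^2z_3-z_1^3$. We show that for large $k$,
$$c\,k^{1/3}\le\operatorname{Tr}\Theta_k^4\le C\,k^{1/3}.$$

The projective space of $R_{\le3}$ maps smoothly into $\mathfrak Q$. By Theorem 4, $\Theta_q$ is a smooth family on this compact manifold. It vanishes when $\deg q\le1$. So $[\Theta_q^4]_2\le C\delta(q)^4$, where $\delta(q)$ is the distance from $q$ to the projective space of $R_{\le1}$.

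Let $\lambda=\sqrt k\,x$ and $p_\lambda=\tau_\lambda p$. By (7), $W_\lambda\Theta W_\lambda^*=\Theta_{p_\lambda}$. By (12), the symbol of $\Theta_k^4$ at $x$ is then at most $C\delta(p_\lambda)^4$. The coefficients of $p_\lambda$ of degree two or more are $O(\sqrt k)$. So $\delta(p_\lambda)\le C\sqrt k/\|p_\lambda\|$, for any fixed norm on $R_{\le3}$.

Where $|x_3|\le\frac12$ we have $|\nabla p(\lambda)|\ge ck$. There the symbol is $O(k^{-2})$, and this region contributes $O(1)$ to (1).

Where $|x_3|>\frac12$, the coefficients $\lambda_3$, $2\lambda_2\lambda_3$ and $p(\lambda)$ of $p_\lambda$ show that
$$\|p_\lambda\|^2/k\ \ge\ c\,\big(1+|\lambda_2|^2+k^{-1/2}|\lambda_1|^3\big).$$
The image of $\dim R_k\,d\sigma$ under $x\mapsto(\lambda_1,\lambda_2)$ is comparable to Lebesgue measure on the ball of radius $\sqrt k$. So this region contributes at most
$$C\int_{\mathbb C^2}\big(1+|\lambda_2|^2+k^{-1/2}|\lambda_1|^3\big)^{-2}d\lambda_1\,d\lambda_2=C'k^{1/3}.$$

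For the lower bound take $q=w_2^2$. The range of $Q_q$ is the Fock space in $w_1,w_3$ tensored with the span of $1$ and $w_2$. On these two summands $\Theta_q$ equals $1$ and $-1$. Hence $\Theta_q^41=1$ and $\Psi(\Theta_q^4,x,0)=1$.

If $|\lambda_2|\le\eta$ and $|\lambda_1|^3\le\eta\sqrt k$, then $p_\lambda/\lambda_3=w_2^2+O(\eta)+o(1)$. By (12) and the continuity of $\Psi$, the symbol of $\Theta_k^4$ is at least $\frac12$ on this set, for a small fixed $\eta$ and large $k$. The set has measure at least $ck^{1/3}$ for $\dim R_k\,d\sigma$, and the symbol is nonnegative everywhere. This gives the lower bound.

## References

[1] W. Arveson, *The Dirac operator of a commuting d-tuple*, J. Funct. Anal. **189** (2002), 53–79.

[2] W. Arveson, *p-summable commutators in dimension d*, J. Operator Theory **54** (2005), 101–117.

[3] M. F. Atiyah, *Resolution of singularities and division of distributions*, Comm. Pure Appl. Math. **23** (1970), 145–150.

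[4] E. Bierstone, P. D. Milman, *Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant*, Invent. Math. **128** (1997), 207–302.

[5] L. Boutet de Monvel, V. Guillemin, *The spectral theory of Toeplitz operators*, Ann. of Math. Studies 99, Princeton Univ. Press, 1981.

[6] L. Boutet de Monvel, J. Sjöstrand, *Sur la singularité des noyaux de Bergman et de Szegő*, Astérisque **34–35** (1976), 123–164.

[7] C. Bruce, A. Dor-On, *A proof of the Arveson–Douglas conjecture*, preprint, 2026, arXiv:2611.37464.

[8] X. Dai, K. Liu, X. Ma, *On the asymptotic expansion of Bergman kernel*, J. Differential Geom. **72** (2006), 1–41.

[9] J.-P. Demailly, *Complex analytic and differential geometry*, Institut Fourier, Grenoble, 2012.

[10] S. Demko, W. F. Moss, P. W. Smith, *Decay rates for inverses of band matrices*, Math. Comp. **43** (1984), 491–499.

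[11] L. Ding, X. Fang, X. Tang, *The homogeneous Arveson–Douglas theorem*, preprint, 2026, arXiv:2611.41335.

[12] L. Ding, X. Fang, X. Tang, *Essential normality and Schatten estimates for polynomial submodules of the Drury–Arveson shift*, preprint, 2026, arXiv:2612.05981.

[13] A. Douady, *Le problème des modules pour les sous-espaces analytiques compacts d'un espace analytique donné*, Ann. Inst. Fourier **16** (1966), 1–95.

[14] R. G. Douglas, *A new kind of index theorem*, in: Analysis, geometry and topology of elliptic operators, World Scientific, 2006, 369–382.

[15] D. Eisenbud, S. Goto, *Linear free resolutions and minimal multiplicity*, J. Algebra **88** (1984), 89–133.

[16] M. Engliš, J. Eschmeier, *Geometric Arveson–Douglas conjecture*, Adv. Math. **274** (2015), 606–630.

[17] S. Finski, *On the full asymptotics of analytic torsion*, J. Funct. Anal. **275** (2018), 3457–3503.

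[18] S. Finski, *Semiclassical Ohsawa–Takegoshi extension theorem and asymptotics of the orthogonal Bergman kernel*, arXiv:2109.06851.

[19] H. Gillet, C. Soulé, *An arithmetic Riemann–Roch theorem*, Invent. Math. **110** (1992), 473–543.

[20] K. Guo, K. Wang, *Essentially normal Hilbert modules and K-homology*, Math. Ann. **340** (2008), 907–934.

[21] L. Hörmander, *An introduction to complex analysis in several variables*, 3rd ed., North-Holland, 1990.

[22] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge Univ. Press, 2010.

[23] M. Kennedy, O. M. Shalit, *Essential normality and the decomposability of algebraic varieties*, New York J. Math. **18** (2012), 877–890.

[24] H. Randriambololona, *Métriques de sous-quotient et théorème de Hilbert–Samuel arithmétique pour les faisceaux cohérents*, J. reine angew. Math. **590** (2006), 67–88.

[25] S. Zelditch, *Szegő kernels and a theorem of Tian*, Internat. Math. Res. Notices (1998), 317–331.
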